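\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
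\newcommand{\meas}{\operatorname{meas}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Gal}{\operatorname{Gal}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Uniform bounds for characters of a $p$-adic reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized characters $|D|^{1/2}\Theta_\pi$ of the irreducible tempered representations of a $p$-adic reductive group are bounded by a constant independent of $\pi$, with no hypothesis on $p$. On compact elements the same bound holds for all irreducible representations, and for the lifted characters of all irreducible mod-$\ell$ representations, uniformly in $\ell\neq p$. This proves a conjecture of Kim, Shin and Templier with the best possible exponent, and answers a question of Marshall and Shin on fixed vectors.
\end{abstract}

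\maketitle

\tableofcontents

\section{A uniform version of Harish-Chandra's bound}

Let $F$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. We normalize $|\varpi|=q^{-1}$ and extend $|\cdot|$ to $\bar F$. Let $G=\bG(F)$ for a connected reductive $F$-group $\bG$. Write $\fg$ for its Lie algebra and $d_G$ for half the number of absolute roots. The Weyl discriminants are $D_G(\gamma)=\prod_\alpha(1-\alpha(\gamma))$ and $D_\fg(X)=\prod_\alpha\alpha(X)$. An element is called regular if its discriminant is non-zero.

A coefficient field will mean an algebraically closed field $C$ of characteristic $\ell\neq p$, possibly $\ell=0$, together with an embedding of its group of roots of unity into $\C^\times$. For $C=\C$ we take the obvious embedding. Following Tsai \cite{Tsa25}, call an open compact subgroup an $\ell'$-subgroup if its pro-order is prime to $\ell$, and let $G_{\ell'}$ be the union of these subgroups. For $\ell=0$ it is the set of all compact elements.

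Let $\pi$ be an irreducible smooth $C$-representation of $G$; it is admissible \cite[II.2.8]{Vig96}. Its restriction to an $\ell'$-subgroup lifts to a complex representation $\pi^\dag$ of that subgroup, unique up to isomorphism. Tsai observed that the characters of these lifts glue to an invariant distribution $\Theta^\dag_\pi$ on $G_{\ell'}$, the {\bf lifted character}. He showed that it is admissible in the sense of Howe and Harish-Chandra \cite[Theorem 3 and Remark 12]{Tsa25}. By \cite[Theorem 16.1]{HC99} it is therefore a locally integrable function, locally constant on the regular set, and $|D_G|^{1/2}\Theta_\pi^\dag$ is locally bounded. For $C=\C$ it is the restriction of the usual character $\Theta_\pi$.

The bound obtained in this way depends on $\pi$. Our main result removes the dependence.

\begin{theorem}\label{thm:main}
There is a constant $c_G$, depending only on $G$, with the following properties.
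\begin{enumerate}[label=(\roman*)]
\item For every coefficient field $C$, every irreducible smooth $C$-representation $\pi$ and every regular $\gamma\in G_{\ell'}$,
\[
|D_G(\gamma)|^{1/2}\,|\Theta^\dag_\pi(\gamma)|\le c_G.
\]
\item For every irreducible tempered complex representation $\pi$ and every regular $\gamma\in G$,
\[
|D_G(\gamma)|^{1/2}\,|\Theta_\pi(\gamma)|\le c_G.
\]
\end{enumerate}
\end{theorem}

For a compact Lie group such a bound is immediate from Weyl's formula. For $\mathrm{SL}_2(F)$ with $p$ odd it can be read off from the tables of Sally and Shalika \cite{SS68}. For general $G$, Kim, Shin and Templier \cite{KST16,KST20} conjectured that $\Theta_\pi(\gamma)/\deg(\pi)$ tends to $0$, with a power saving, as the formal degree $\deg(\pi)$ grows. They proved estimates of this kind for tame supercuspidal representations. Part (ii) is the strongest form of their conjecture; see Corollary \ref{cor:KST}.

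Explicit character formulas such as \cite{KM06,Spi18,FKS23} need hypotheses on $p$. They also involve Fourier transforms of orbital integrals that vary with $\pi$, whereas Herb's global bound \cite{Her01} concerns a fixed regular orbit. The recent estimates in \cite{Tsa26,AGKS26} depend on $\pi$ or on its depth. As far as we know, Theorem \ref{thm:main} is new even for complex representations of $\mathrm{GL}_n(F)$ with $n$ arbitrary.

We take our approach to the case $\ell>0$ from \cite{Tsa25}. A character is treated as an invariant function glued from representations of compact open subgroups. Irreducibility is used only over $C$, to constrain those representations, and all estimates are made on the lifts. We never construct a representation of $G$, which is why $p$ can be arbitrary.

The constraint we need is a quantitative form of admissibility, Theorem \ref{thm:mult}. We prove it by running Bernstein's argument \cite{Ber74} for subgroups modelled on those of Adler and Yu \cite{Adl98,Yu01}. In \S\ref{sec:max} we turn the contraction argument of Howe \cite{How74} into a maximum principle, and use it to show that estimates survive rescaling. In \S\ref{sec:descent} we conclude by Harish-Chandra's method of descent and homogeneity.

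\subsection*{Notation}
Let $\langle\,,\rangle$ be the trace form of a faithful representation of $\bG$. It is non-degenerate on the Lie algebra of every reductive subgroup. Fix a non-trivial character $\psi:F\to\C^\times$ that is trivial on $\cO$, and put $\psi_\xi(X)=\psi(\langle\xi,X\rangle)$. For a lattice or subspace $\Lambda\subset\fg$ put $\Lambda^\perp=\{\xi:\psi_\xi|_\Lambda=1\}$. We write $g\xi$ for $\Ad(g)\xi$, and $\avg$ for an average with respect to Haar measure. A lattice $\fj$ is {\bf small} if it lies in a fixed neighborhood of $0$ on which $\exp$ is defined and injective, and $[\fj,\fj]\subset p^2\fj$. Standard facts on lattices are collected in Appendix \ref{app}.

Fix a Cartan subalgebra of $\fg\otimes\bar F$, with a norm invariant under the absolute Weyl group $W$. The semisimple part of any $\xi\in\fg$ determines a $W$-orbit in it. Let $\dist(\xi,\xi')$ be the distance between the orbits of $\xi$ and $\xi'$. This is a pseudometric, unchanged when either argument is conjugated. For a Cartan subalgebra $\ft\subset\fg$ and $R>0$,
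\begin{equation}\label{eq:ball}
\meas\{z\in\ft:\dist(z,\xi)\le R\}\ \text{ is bounded independently of }\xi,
\end{equation}
since the set is covered by $|W|$ balls of fixed radius.

\section{Norms attached to a semisimple element}\label{sec:norms}

Fix a Cartan subalgebra $\ft$, with absolute root system $\Phi$. Implied constants may depend on $\ft$, but never on $z\in\ft$. There is an orthogonal decomposition $\fg=\bigoplus_o\fg_o$, indexed by the orbits $o$ of $\{\pm1\}\times\Gal(\bar F/F)$ on $\Phi\cup\{0\}$. Fix a norm on $\fg$ of the form $|X|=\max_o|X_o|$. For $z\in\ft$ put $w_\alpha(z)=\max(1,|\alpha(z)|)$. This depends only on the orbit of $\alpha$, and we define
\[
\|X\|_z=\max_o w_o(z)^{1/2}|X_o|,\qquad \|\xi\|_z^*=\max_o w_o(z)^{-1/2}|\xi_o|,
\]
\[
M_z=\{X\in\fg:\|X\|_z\le1\},\qquad h(z)=\prod_{\alpha\in\Phi}w_\alpha(z).
\]
The two norms are dual up to bounded factors, and $\|\cdot\|^*_z\le|\cdot|\le\|\cdot\|_z$. A $\|\cdot\|_z^*$-ball of fixed radius has measure $\asymp h(z)^{1/2}$. From $w_{\alpha+\beta}\le\max(w_\alpha,w_\beta)$ and $|\alpha(z)|\le w_\alpha(z)$ we get
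\begin{equation}\label{eq:bracket}
\|[X,Y]\|_z\ll\|X\|_z\|Y\|_z,\qquad |\langle z,[X,Y]\rangle|\ll\|X\|_z\|Y\|_z.
\end{equation}

\begin{definition}
Let $H$ be a twisted Levi subgroup whose Lie algebra $\fh$ contains $\ft$. A {\bf generic sequence} for $H$ is a sequence $(z_j)$ in the center of $\fh$ such that $|\alpha(z_j)|\to\infty$ for every $\alpha\in\Phi$ that is not a root of $H$.
\end{definition}

Every sequence in $\ft$ has a subsequence that differs from a generic sequence by a bounded one. Indeed, we may assume that each root is either bounded or tends to infinity along it. The bounded roots form a Galois-stable Levi subsystem, which defines $H$, and we project to the center of $\fh$ along $[\fh,\fh]$. A bounded change of $z$ changes the two norms and $h(z)$ by bounded factors. We will prove uniform statements by applying this remark to a sequence of counterexamples.

When working with a sequence we suppress the index $j$. The symbols $O(1)$ and $o(1)$ refer to $j\to\infty$, and assertions are meant for large $j$. We put $\fq=\fh^\perp$.

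\begin{lemma}\label{lem:slice}
Let $z$ be a generic sequence for $H$, and let $\xi\in\fg$ satisfy $\|\xi-z\|^*_z=O(1)$. Errors below are measured in $\|\cdot\|_z^*$.
\begin{enumerate}[label=(\roman*)]
\item If $Y\in\fq$ and $\|Y\|_z=O(1)$, then $e^Y\to1$ and
\[
e^Y\xi=\xi+[Y,z]+\pr_\fh\left([Y,\xi-z]+\tfrac12[Y,[Y,z]]\right)+o(1).
\]
\item There is such a $Y$ with $e^Y\xi\in\fh$. It satisfies $[Y,z]=-\pr_\fq\xi+o(1)$, and $|e^Y\xi-z|=O(1)$.
\item If $\eta,\eta'\in\fh$ are bounded and $g\in G$ satisfies $g(z+\eta)=z+\eta'$, then $g\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\fq$ we have $|Y|=o(1)\|Y\|_z$ and $\|[Y,z]\|_z^*\asymp\|Y\|_z$. For roots $\alpha,\beta$ outside $H$ we have $w_{\alpha+\beta}=o(w_\alpha w_\beta)$. Hence
\begin{equation}\label{eq:qq}
\|[Y,Y']\|_z=o(1)\,\|Y\|_z\|Y'\|_z\qquad(Y,Y'\in\fq).
\end{equation}
Now use operator norms for $\|\cdot\|_z^*$. By duality from \eqref{eq:bracket} and \eqref{eq:qq}, $\ad Y$ has norm $\ll\|Y\|_z$ and $\pr_\fq\circ\ad Y$ has norm $o(1)\|Y\|_z$. Since $[\fq,\fh]\subset\fq$, the product $\ad Y\circ\ad Y'$ has norm $o(1)\|Y\|_z\|Y'\|_z$. Expanding $e^{\ad Y}\xi$ gives (i).

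The same expansion shows that $\pr_\fq(e^Y\xi)-\pr_\fq\xi-[Y,z]$ is a power series in $Y$ whose size and Lipschitz constant are $o(1)$ on any $\|\cdot\|_z$-ball of fixed radius. The contraction principle gives a $Y$ with $\pr_\fq(e^Y\xi)=0$. The rest of (ii) follows from (i), because the three norms agree on $\fh$.

For (iii) we work over $\bar F$. Taking semisimple parts and conjugating within $H$, we may assume that $\eta,\eta'$ are bounded elements of $\ft\otimes\bar F$. Then $g$ is the product of a representative of some $w\in W$ and an element of the centralizer of $z+\eta$. That centralizer is connected, and its roots are roots of $H$. Also $(w-1)z$ is bounded. Now $w$ is a product of reflections in roots that vanish on its fixed space. These roots factor through $w-1$, so they are bounded on $z$ and are roots of $H$. Thus $g\in H$.
\end{proof}

\begin{lemma}\label{lem:unif}
Fix an open subgroup $K\subset G$, a lattice $L\subset\fg$ and $R>0$. There are $R',\epsilon>0$ such that the following hold for all $z\in\ft$.
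\begin{enumerate}[label=(\roman*)]
\item If $\|\xi-z\|_z^*\le R$, then $\dist(\xi,z)\le R'$, and $|k\xi-z|\le R'$ for some $k\in K$.
\item If $|\xi-z|\le R$ and $\|\xi'-\xi\|_z^*\le\epsilon$, then $\xi'\in K(\xi+L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $R'\to\infty$, respectively $\epsilon\to0$. We may assume that $z$ is generic. Then Lemma \ref{lem:slice}(ii) gives a contradiction in case (i).

In case (ii), the $\fq$-components of $\xi$ and $\xi'$ are $o(1)$ in $\|\cdot\|^*_z$. So the elements $Y,Y'$ that conjugate them into $\fh$ are $o(1)$ in $\|\cdot\|_z$. By Lemma \ref{lem:slice}(i),
\[
e^Y\xi=\pr_\fh\xi+o(1)=\pr_\fh\xi'+o(1)=e^{Y'}\xi'+o(1).
\]
These errors lie in $\fh$, so they tend to $0$ for $|\cdot|$. As $e^Y,e^{Y'}\to1$, we get $\xi'\in K(\xi+L)$, a contradiction.
\end{proof}

\section{Dimensions of eigenspaces}

By \eqref{eq:bracket} there is an $a_0$ such that, for all $a\ge a_0$ and $z\in\ft$, the lattice $\fj=\varpi^aM_z$ is small and $\langle z,[\fj,\fj]\rangle\subset p\cO$. Then $\psi_z\circ\log$ is a character of the pro-$p$ group $\exp\fj$ (Appendix \ref{app:exp}). Its values are $p$-power roots of unity, so we may view it as a character over any coefficient field. Let $m_\pi(z,a)$ be the dimension of its eigenspace in $\pi$. This is also the dimension of its eigenspace in $\pi^\dag$.

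\begin{theorem}\label{thm:mult}
For fixed $\ft$ and $a\ge a_0$, the integral $\int_\ft m_\pi(z,a)\,dz$ is bounded independently of $C$ and of the irreducible representation $\pi$.
\end{theorem}

\begin{proof}
For a small lattice $\fj$ on whose exponential $\psi_z$ defines a character, let $\varepsilon_{\fj,z}$ be the corresponding idempotent in the Hecke algebra of $G$ over $C$. If $\varepsilon_{\fj,z}\,g\,\varepsilon_{\fj',z'}\neq0$, then $\psi_z$ and $\psi_{gz'}$ agree on $\fj\cap g\fj'$. This means that
\begin{equation}\label{eq:intertwine}
(z+\fj^\perp)\cap g(z'+\fj'^\perp)\neq\emptyset.
\end{equation}
Suppose $m_\pi(z,a)$ and $m_\pi(z',a)$ are both non-zero. Since $\pi$ is irreducible, \eqref{eq:intertwine} holds for some $g$, and Lemma \ref{lem:unif}(i) bounds $\dist(z,z')$. By \eqref{eq:ball}, the support of $m_\pi(\cdot,a)$ has bounded measure. It remains to bound $m_\pi(z,a)$ itself.

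Suppose $m_\pi(z,a)\to\infty$ along a sequence of triples $(C,\pi,z)$. Increasing $a$ can only increase $m_\pi$, and for large $a$ a given bounded change of $z$ does not affect $\psi_z$ on $\varpi^aM_z$. So we may assume that $z$ is generic for some $H$.

\emph{Step 1: a subgroup adapted to $H$.} Let $A$ be a maximal split torus of $H$, let $Z$ be its centralizer in $H$, and take $K_H$ and $\Lambda$ as in Appendix \ref{app:BT}. Decompose $\fq=\bigoplus_\tau\fq_\tau$ according to the orbits of $\{\pm1\}\times\Gal(\bar F/F)$ on the weights of the connected center of $H$. Then $w_\alpha(z)$ takes a single value $w_\tau$ on the roots in $\fq_\tau$. Choose integers $k_\tau$ with $q^{2k_\tau}\asymp w_\tau$, and put
\[
\fj=\varpi^{b'}(\Lambda\cap\fh)\oplus\bigoplus_\tau\varpi^{b+k_\tau}(\Lambda\cap\fq_\tau),\qquad
\fr=\{Y\in\fq:[Y,z]\in\fj^\perp\}.
\]
Here $b$ and then $b'$ are chosen large, independently of $j$. In particular $\fj\subset\varpi^aM_z$. The lattice $\fr$ lies in a $\|\cdot\|_z$-ball whose radius is independent of $j$ and of $b'$. Hence for large $b'$ we have
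\[
[\fj+\fr,\fj+\fr]\subset p^2\fj,\qquad e^Yz\in z+\fj^\perp\quad(Y\in\fr).
\]
The first inclusion follows from \eqref{eq:bracket}, \eqref{eq:qq} and $[\fh,\fq]\subset\fq$. The second follows from Lemma \ref{lem:slice}(i).

Thus $J=\exp\fj$ is a normal subgroup of bounded index in $J^\sharp=\exp(\fj+\fr)$. The idempotent $\varepsilon=\varepsilon_{\fj,z}$ commutes with $J^\sharp$, and also with $K_H$. Moreover $n:=\dim\varepsilon\pi\ge m_\pi(z,a)$.

\emph{Step 2: its Hecke algebra.} Suppose $\varepsilon g\varepsilon\neq0$. By \eqref{eq:intertwine}, $g$ conjugates one element of $z+\fj^\perp$ to another. By Lemma \ref{lem:slice}(ii), each of the two is conjugate under $\exp\fr$ to an element $z+\eta$ with $\eta\in\fh$ bounded. Lemma \ref{lem:slice}(iii) gives
\begin{equation}\label{eq:support}
g\in J^\sharp HJ^\sharp=J^\sharp K_HZK_HJ^\sharp.
\end{equation}

The weights of $A$ on $\fg$ cut $X_*(A)\otimes\R$ into finitely many closed chambers $\sigma$. Let $Z_\sigma$ be the preimage of $\sigma$ under the translation map $v$ of Appendix \ref{app:BT}. Each chamber gives a decomposition $J=J^+J^0J^-$ according to the sign of the weights. Elements of $Z_\sigma$ contract $J^+$ and normalize $J^0$, and their inverses contract $J^-$. The character $\psi_z$ is trivial on $J^\pm$ and is $Z$-invariant on $J^0$. Therefore
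\[
\varepsilon u\varepsilon\cdot\varepsilon u'\varepsilon=\varepsilon uu'\varepsilon\qquad(u,u'\in Z_\sigma).
\]
The monoid $A_\sigma=Z_\sigma\cap\{\lambda(\varpi):\lambda\in X_*(A)\}$ is finitely generated. So $\varepsilon A_\sigma\varepsilon$ spans a commutative algebra $\mathcal C_\sigma$ with at most $r$ generators, where $r\ge 1$ is independent of $j$. Also $Z_\sigma$ is a finite union of sets $(Z\cap K_H)uA_\sigma$ with $u\in Z_\sigma$.

The indices $[J^\sharp:J]$ and $[K_H:K_H\cap J]$ are bounded. Hence \eqref{eq:support} shows that the Hecke algebra of $\varepsilon$ is a sum of $O(1)$ subspaces of the form $x\,\mathcal C_\sigma\,y$, with $x,y$ in that algebra.

\emph{Step 3: counting.} The Hecke algebra of $\varepsilon$ acts irreducibly on $\varepsilon\pi$, so its image has dimension $n^2$ by Burnside's theorem. A commutative algebra of $n\times n$ matrices with $r$ generators has dimension at most $n^{2-2^{1-r}}$. This is \cite[Lemma 4.10]{BZ76}, whose proof is valid over any algebraically closed field. Thus $n^2\ll n^{2-2^{1-r}}$. So $n$ is bounded, a contradiction.
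\end{proof}

\section{A maximum principle for Fourier coefficients}\label{sec:max}

Fix a maximal split torus $A_0$ of $G$, and let $K_0$ be the stabilizer of a special point in its apartment. A lattice $\fk\subset\fg$ is {\bf standard} if it is $K_0$-stable and is the sum of its intersections with the weight spaces of $A_0$. Such lattices exist by Appendix \ref{app:BT}, and we may shrink them by powers of $\varpi$. Fix one and put $L=\fk^\perp$, which is also standard.

By a {\bf class function} on $\fk$ we mean an integrable function $\theta$, defined and locally constant on the regular elements, such that $\theta(gX)=\theta(X)$ whenever $g\in G$ and $X,gX\in\fk$. Its Fourier coefficients
\[
\hat\theta(\xi)=\avg_{X\in\fk}\theta(X)\psi_{-\xi}(X)
\]
are invariant under $K_0$ and under translation by $L$. For a lattice $\fl\subset\fk$ and $x\in\fk$ we have
\begin{equation}\label{eq:fourier}
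\avg_{X\in\fl}\theta(x+X)\psi_{-\xi}(X)=\sum_{\xi'\in(\xi+\fl^\perp)/L}\hat\theta(\xi')\psi_{\xi'}(x).
\end{equation}

\begin{definition}
A family $\cF$ of class functions on $\fk$ is {\bf controlled} if, for every Cartan subalgebra $\ft$ and every lattice $\Omega\subset\fg$, the integral
\[
\int_\ft h(z)^{1/2}\sup_{\xi\in z+\Omega}|\hat\theta(\xi)|\,dz
\]
is bounded independently of $\theta\in\cF$.
\end{definition}

\begin{theorem}\label{thm:scale}
If $\cF$ is controlled, then so is the family of all functions
\[
X\mapsto|t|^{d_G}\,\theta(X_c+tX),
\]
where $\theta\in\cF$, $0\ne t\in\cO$, and $X_c\in\fk$ is central in $\fg$.
\end{theorem}

Control concerns only the coefficients near a Cartan subalgebra, whereas rescaling adds up coefficients over large sets. We will show that the other coefficients are iterated averages of the ones we control.

Let $T(\xi)$ be the algebra endomorphism of the exterior algebra $\bigwedge\fg$ induced by $\ad\xi$. Let $N(\xi)\in q^{\Z_{\ge0}}$ be its operator norm for the lattice $\bigwedge L$. The function $N$ is $K_0$-invariant. Expanding minors shows that $N(\xi+l)\le c_0N(\xi)$ for all $l\in L$, with $c_0$ independent of $\xi$. We say that $\xi$ {\bf descends} if there is a $g\in G$ such that the set $B=\xi+L+g^{-1}L$ satisfies
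\begin{enumerate}[label=(D\arabic*)]
\item $B\subset K_0(\xi+L)$;
\item $N(g\xi')<N(\xi)$ for all $\xi'\in B$.
\end{enumerate}
This property is $K_0$-invariant.

\begin{lemma}\label{lem:terminal}
There are finitely many Cartan subalgebras $\ft_i$ and a lattice $\Omega_0\supset L$ such that every $\xi$ outside $\bigcup_iK_0(\ft_i+\Omega_0)$ descends.
\end{lemma}

\begin{proof}
The Cartan subalgebras form countably many $K_0$-orbits. Let $\ft_1,\ft_2,\dots$ represent them. If the lemma fails, there is a sequence $\xi=(\xi_j)$ of elements that do not descend, with $\xi_j\notin K_0(\ft_i+\varpi^{-j}L)$ for $i\le j$. We are free to pass to subsequences and to conjugate each term by $K_0$.

\emph{Step 1: a nilpotent limit.} Choose a twisted Levi subalgebra $\fh$ of minimal dimension for which we can arrange that $\xi\in\fh$, that $\ad\xi$ is invertible on $\fq=\fh^\perp$, and that its inverse there is $o(1)$. The choice $\fh=\fg$ satisfies these conditions. Write $\xi=z+\eta$, with $z$ central in $\fh$ and $\eta\in[\fh,\fh]$. The center of $\fh$ lies in a Cartan subalgebra, so $|\eta|\to\infty$. We may therefore choose scalars $t\to0$ with $t\eta\to x\neq0$.

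Suppose the semisimple part of $x$ is non-zero, and let $\fh'\subsetneq\fh$ be its centralizer in $\fh$. Then $\ad x$ is invertible on $\fh/\fh'$, so the conjugation map $H\times\fh'\to\fh$ is submersive at $(1,x)$. After conjugating by elements of $H$ that tend to $1$, we get $t\eta\in\fh'$ and still $t\eta\to x$. Then $\xi\in\fh'$, and the inverse of $\ad\xi$ on $\fh/\fh'$ is $O(|t|)$. This contradicts minimality. So $x$ is nilpotent.

An $\mathfrak{sl}_2$-triple for $x$ in $\fh$ defines a parabolic subalgebra of $\fg$ whose nilradical $\fn$ satisfies
\[
x\in\fn\subset\fq+[\fh,x].
\]
By the Iwasawa decomposition we may conjugate everything by a fixed element of $K_0$ so that $\fn$ is the sum of the positive weight spaces of a cocharacter $\lambda$ of $A_0$. Fix $m$ with $c_0q^{-2m}<1$ and put $g=\lambda(\varpi)^m$. We show that $\xi$ descends by means of $g$, which is a contradiction.

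\emph{Step 2: two approximate identities.} Let $\xi'=\xi+l$, where $l$ is any bounded sequence. We claim:
\begin{enumerate}[label=(\alph*)]
\item for bounded $u\in\fn$ there is $Y=o(1)$ with $[Y,\xi']=u+o(1)$;
\item there is $x'=x+o(1)$ with $[x',\xi']=o(1)$.
\end{enumerate}
For (a), write $u=u_1+[u_2,x]$ with bounded $u_1\in\fq$ and $u_2\in\fh$. Take $Y=-(\ad\xi)^{-1}u_1+tu_2$. For (b), take $x'=t(\eta+\pr_\fh l)+y$, where $y\in\fq$ solves $[y,\xi]=-[x,\pr_\fq l]$. Then $y=o(1)$, and the first summand of $x'$ commutes with $\xi+\pr_\fh l$. This gives (b).

\emph{Step 3: proof of} (D1). Since $L$ is standard, $L+g^{-1}L$ is the sum of $L$ and a bounded subset of $\fn$. For $u$ in this subset, (a) gives $Y=o(1)$ with $e^Y\xi=\xi+u+o(1)$. Hence $\xi+u+L=e^Y(\xi+L)$.

\emph{Step 4: proof of} (D2). Suppose (D2) fails along a subsequence, at points $\xi'\in B$. By (D1) we have $N(\xi')\le c_0N(\xi)$. Multiply $T(\xi')$ by a scalar of absolute value $N(\xi)^{-1}$. Along a further subsequence the result converges to an operator $\omega$ of norm at most $c_0$.

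Write $\iota_y$ for contraction with $\langle y,\cdot\rangle$. We have
\[
[\xi',Y]\wedge T(\xi')v=T(\xi')(Y\wedge v),\qquad \iota_{x'}\,T(\xi')=T(\xi')\,\iota_{[x',\xi']}.
\]
By (a) and (b), every $v$ in the image of $\omega$ satisfies $\fn\wedge v=0$ and $\iota_xv=0$.

The first condition makes $v$ divisible by $\det\fn$. So all $\lambda$-weights of $v$ are non-negative. Its weight zero component $v_0$ is divisible by $\det\fn\wedge\det\bar\fn$, where $\bar\fn$ is the opposite nilradical. Let $x_1$ be the non-zero component of $x$ of lowest weight. The component of $\iota_xv$ of that weight is $\iota_{x_1}v_0$. Since $x_1$ pairs non-trivially with $\bar\fn$, this vanishes only if $v_0=0$. Thus the image of $\omega$ lies in positive weights.

The transpose of $T(\xi')$ is $T(-\xi')$, so in each degree $\omega$ is its own transpose up to sign. Hence $\omega$ kills all non-negative weights. It follows that
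\[
\lim N(g\xi')/N(\xi)=\|g\omega g^{-1}\|\le c_0q^{-2m}<1.
\]
This contradicts the choice of $\xi'$.
\end{proof}

For a $G$-invariant measurable function $\phi\ge0$ on $\fg$, put
\[
\mass(\phi)=\sum_{\ft'}\int_{\ft'}|D_\fg(Y)|^{1/2}\phi(Y)\,dY,
\]
where $\ft'$ runs over representatives of the finitely many conjugacy classes of Cartan subalgebras.

\begin{lemma}\label{lem:mass}
For a fixed Cartan subalgebra $\ft$ and lattice $\Omega$, and all such $\phi$,
\[
\int_\ft h(z)^{1/2}\Big(\int_{z+\Omega}\phi\Big)dz\ll\mass(\phi).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ball}, it suffices to find $R$ such that, uniformly in $z$ and $\phi$,
\begin{equation}\label{eq:localmass}
h(z)^{1/2}\int_{z+\Omega}\phi\ll\sum_{\ft'}\int_{Y\in\ft',\ \dist(Y,z)\le R}|D_\fg(Y)|^{1/2}\phi(Y)\,dY.
\end{equation}
It is enough to check this along a generic sequence $z$. We may enlarge $\Omega$ to a lattice $\Omega_\fh\oplus\Omega_\fq$. For $u\in\Omega_\fq$ let $Y_u\in\fq$ solve $[Y_u,z]=u$. The map
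\[
\eta+u\mapsto e^{Y_u}(z+\eta)-z
\]
differs from the identity of $\Omega$ by a power series with coefficients $o(1)$. So it is a measure-preserving bijection of $\Omega$, and
\[
\int_{z+\Omega}\phi=\meas(\Omega_\fq)\int_{\Omega_\fh}\phi(z+\eta)\,d\eta.
\]
By \cite[Theorem 13]{HC70}, the orbital integral of $1_{\Omega_\fh}$ at a regular $\eta\in\fh$ is $\ll|D_\fh(\eta)|^{-1/2}$. On each Cartan subalgebra of $\fh$ it vanishes outside a bounded set. Weyl's integration formula for $\fh$ therefore bounds the last integral by a finite sum of integrals of $|D_\fh(\eta)|^{1/2}\phi(z+\eta)$ over these bounded sets. On them $|D_\fg(z+\eta)|=h(z)|D_\fh(\eta)|$, which gives \eqref{eq:localmass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Translation by $X_c$ does not change $|\hat\theta|$, so assume $X_c=0$. Take $\ft_i$ and $\Omega_0$ from Lemma \ref{lem:terminal}. By Lemma \ref{lem:unif}(i) there is an $R$ with $\dist(\xi,z)\le R$ whenever $z\in\ft_i$ and $\xi\in z+\Omega_0$. For $\theta\in\cF$ define the invariant function
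\[
\phi(\xi)=\sum_i\frac1{\meas(\ft_i\cap\Omega_0)}\int_{z\in\ft_i,\ \dist(\xi,z)\le R}\ \sup_{z+\Omega_0}|\hat\theta|\ dz.
\]
When $\dist(\xi,z)\le R$ we have $|D_\fg(\xi)|\ll h(z)$. Since $\cF$ is controlled, \eqref{eq:ball} gives $\mass(\phi)\ll1$. Put $\bar\phi(\xi)=\avg_{\xi+L}\phi$. We claim that
\begin{equation}\label{eq:max}
|\hat\theta(\xi)|\le\bar\phi(\xi)\qquad\text{for all }\xi\in\fg.
\end{equation}
On $\bigcup_iK_0(\ft_i+\Omega_0)$ this holds by construction. For other $\xi$ we use induction on $N(\xi)$. Choose $g$ and $B$ as in (D1) and (D2). Since $\theta$ is a class function,
\[
\avg_{\fk\cap g^{-1}\fk}\theta\,\psi_{-\xi}=\avg_{g\fk\cap\fk}\theta\,\psi_{-g\xi}.
\]
By \eqref{eq:fourier} this says that $\int_B\hat\theta=\int_{gB}\hat\theta$. Likewise $\int_B\bar\phi=\int_{gB}\bar\phi$, because $B$ and $gB$ are unions of $L$-cosets and $\phi$ is invariant. Both $\hat\theta$ and $\bar\phi$ are constant on $B$ by (D1). So (D2) and the induction hypothesis give
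\[
|\hat\theta(\xi)|=\big|\avg_{gB}\hat\theta\big|\le\avg_{gB}\bar\phi=\bar\phi(\xi),
\]
which proves \eqref{eq:max}.

Now put $\theta_t(X)=|t|^{d_G}\theta(tX)$ and $\phi_t(\xi)=|t|^{d_G-\dim\fg}\phi(t^{-1}\xi)$. Formula \eqref{eq:fourier} for $\fl=t\fk$, together with \eqref{eq:max}, gives $|\hat\theta_t(\xi)|\le\avg_{\xi+L}\phi_t$. The function $|D_\fg|^{1/2}$ is homogeneous of degree $d_G$, and a Cartan subalgebra has dimension $\dim\fg-2d_G$. Hence $\mass(\phi_t)=\mass(\phi)$. Lemma \ref{lem:mass}, applied to lattices $\Omega\supset L$, shows that the $\theta_t$ form a controlled family.
\end{proof}

\section{Descent to centralizers}\label{sec:descent}

Let $s\in G$ be semisimple and compact modulo the center. Choose an open pro-$p$ subgroup $K$ normalized by $s$. Let $\Pi_s$ consist of the irreducible representations $\pi$ of the following two kinds:
\begin{itemize}
\item those over a coefficient field for which $s\in G_{\ell'}$;
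\item complex ones with unitary central character, for which we put $\pi^\dag=\pi$ and $\Theta_\pi^\dag=\Theta_\pi$ on all of $G$.
\end{itemize}
In the first case $\langle s\rangle K$ is an $\ell'$-subgroup. In both cases, then, $\Theta_\pi^\dag$ restricts on $\langle s\rangle K$ to the character of an admissible \emph{unitary} representation $\pi^\dag$ of that group.

\begin{lemma}\label{lem:descent}
In each of the following cases, the given family is controlled on every sufficiently small standard lattice $\fk'$ of the centralizer $\fg'$.
\begin{enumerate}[label=(\roman*)]
\item $\fg'$ is the centralizer of a semisimple $X_0\in\fk$. The family consists of the functions $\theta'(X)=\theta(X_0+X)$, for $\theta$ in a controlled family on $\fk$.
\item $\fg'$ is the centralizer of $s$. The family consists of the functions $\theta'(X)=\Theta_\pi^\dag(se^X)$, for $\pi\in\Pi_s$.
\end{enumerate}
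\end{lemma}

\begin{proof}
Take $\fk'$ so small that, for $X\in\fk'$, the eigenvalues of $\ad X$ on $\fg$ have absolute value at most $|p|^2$. In case (i) we also require that $\fk'\subset\fk$ and that $|\det(\ad(X_0+X)|\fg'^\perp)|$ be constant on $\fk'$. In case (ii) we require that $\exp\fk'\subset K$ and that $|\det(1-\Ad(se^X)|\fg'^\perp)|$ be constant. The conjugation map is then submersive along the slice. So each $\theta'$ is integrable, and is a class function for the connected centralizer.

Fix a Cartan subalgebra $\ft\subset\fg'$ and a lattice $\Omega'\subset\fg'$. Then $\ft$ is also a Cartan subalgebra of $\fg$. Both $\fg'$ and $\fg'^\perp$ are sums of spaces $\fg_o$, so the norms of \S\ref{sec:norms} for $\fg'$ are restrictions of those for $\fg$. Primes will refer to $\fg'$. Let $z\in\ft$ and $\xi\in z+\Omega'$. All constants below are independent of $z$, $\xi$ and $\theta'$.

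\emph{Step 1: localization.} By Lemma \ref{lem:unif}(ii), $\hat\theta'$ is constant on $\xi+L'+B$, where $B\subset\fg'$ is a $\|\cdot\|_z^*$-ball of fixed radius. This set contains $\gg h'(z)^{1/2}$ cosets of $L'$. Put $\fl=\fk'\cap B^\perp$, on which $\|\cdot\|_z\ll1$. By \eqref{eq:fourier},
\[
h'(z)^{1/2}|\hat\theta'(\xi)|\ll\big|\avg_{\fl}\theta'\psi_{-\xi}\big|.
\]
For a large constant $a$, the lattice $\varpi^aM'_z$ is contained in $\fl$, and $\psi_\xi=\psi_z$ on it. Cutting $\fl$ into cosets, we get
\begin{equation}\label{eq:I}
h'(z)^{1/2}|\hat\theta'(\xi)|\ll\sup_{X_1\in\fl}|I(X_1)|,
\end{equation}
where
\[
I(X_1)=\avg_{X\in\varpi^aM_z'}\theta'(X_1+X)\psi_{-z}(X).
\]

\emph{Step 2: a change of variables.} Fix $X_1\in\fl$. In case (i) put $x=X_0+X_1$, and in case (ii) put $\gamma=se^{X_1}$. For $X\in\fg'$ and $Y\in\fg'^\perp$ near $0$, define respectively
\[
f(X+Y)=\Ad(e^Y)(x+X)-x,\qquad
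f(X+Y)=\log\big(\gamma^{-1}\,e^Yse^{X_1+X}e^{-Y}\big).
\]
We claim that, with respect to $\|\cdot\|_z$, the map $f$ is given on a ball of fixed radius by a power series with bounded coefficients.

In case (i) this follows from \eqref{eq:bracket}, since $X_0\in\ft$ and so $\|x\|_z\ll1$. In case (ii), $\Ad(s)$ preserves each $\fg_o$ and is therefore bounded. The operator $\ad X_1$ is bounded, and its eigenvalues are at most $|p|^2$. By the Cayley--Hamilton theorem, the norm $\max_{k\ge0}|p|^{-2k}\|(\ad X_1)^k(\cdot)\|_z$ is uniformly equivalent to $\|\cdot\|_z$. In it $\ad X_1$ has norm at most $|p|^2$. The claim follows by applying the Campbell--Hausdorff series (Appendix \ref{app:exp}) to
\[
e^{f(X+Y)}=e^{\Ad(\gamma^{-1})Y}\cdot\big(e^{-X_1}e^{X_1+X}\big)\cdot e^{-Y}.
\]

The linear part $f_1$ of $f$ preserves $\fg'$ and $\fg'^\perp$. In case (i) it acts on them by $1$ and $-\ad x$. In case (ii) it acts by $(1-e^{-\ad X_1})/\ad X_1$ and $\Ad(\gamma^{-1})-1$. Thus $f_1$ is bounded and $|\det f_1|$ is a positive constant, so $f_1^{-1}$ is bounded too. For large $a$, the map $f$ is therefore a bijection with constant Jacobian from $\varpi^aM_z$ onto the lattice $\fj=f_1(\varpi^aM_z)$. Moreover
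\[
\varpi^{a+c}M_z\subset\fj\subset\varpi^{a-c}M_z,
\]
with $c$ independent of $a$.

The difference $f(X+Y)-X$ is the sum of an element of $\fg'^\perp$ and a convergent series of brackets $[U,V]$ with $\|U\|_z\|V\|_z\ll|\varpi|^a$. Since $z\in\fg'$, \eqref{eq:bracket} gives $\psi_z(f(X+Y))=\psi_z(X)$ for large $a$. Now average $I(X_1)$ over conjugation by $e^Y$, for $Y\in\varpi^aM_z\cap\fg'^\perp$. In the two cases we obtain
\[
I(X_1)=\avg_{V\in\fj}\theta(x+V)\psi_{-z}(V),\qquad
I(X_1)=\avg_{V\in\fj}\Theta^\dag_\pi(\gamma e^V)\psi_{-z}(V).
\]

\emph{Step 3: the estimates.} In case (i), \eqref{eq:fourier} bounds $|I(X_1)|$ by the sum of $|\hat\theta|$ over the $O(h(z)^{1/2})$ cosets of $L$ in $z+\fj^\perp$. By Lemma \ref{lem:unif}(i), each of them is $K_0$-conjugate to a coset in $z+\Omega$, for a fixed lattice $\Omega$. So
\[
|I(X_1)|\ll h(z)^{1/2}\sup_{z+\Omega}|\hat\theta|.
\]

In case (ii), for large $a$ the set $\exp\fj$ is a subgroup of $K$, and $\psi_z\circ\log$ is a character of it. Then $I(X_1)$ is the trace of the unitary operator $\pi^\dag(\gamma)$ composed with the orthogonal projection onto the eigenspace of this character. Such a trace is at most the rank of the projection. The rank can be computed in $\pi$ instead of $\pi^\dag$, so
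\[
|I(X_1)|\le m_\pi(z,a+c).
\]

Insert these bounds in \eqref{eq:I} and integrate over $z$. The result is bounded, by hypothesis in case (i) and by Theorem \ref{thm:mult} in case (ii).
\end{proof}

\begin{theorem}\label{thm:lie}
Let $\cF$ be a controlled family and $\ft$ a Cartan subalgebra. There is a neighborhood of $0$ in $\ft$ on whose regular elements $|D_\fg|^{1/2}|\theta|$ is bounded, uniformly in $\theta\in\cF$.
\end{theorem}

\begin{proof}
We use induction on $\dim\fg$. If $\fg$ is abelian, then $h=1$ and $|\theta|\le\sum_{\fg/L}|\hat\theta|\ll1$.

Otherwise let $S$ be the compact set $\ft\cap[\fg,\fg]\cap(\fk\setminus\varpi\fk)$. Every regular $X\in\ft$ near $0$ can be written as $X_c+tX'$, with $X_c\in\fk$ central, $0\neq t\in\cO$ and $X'\in S$. Then
\[
|D_\fg(X)|^{1/2}\,\theta(X)=|D_\fg(X')|^{1/2}\cdot|t|^{d_G}\theta(X_c+tX').
\]
By Theorem \ref{thm:scale}, it is enough to prove a uniform bound on $S$ for every controlled family.

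The centralizer $\fg'$ of a point $X_0\in S$ is smaller than $\fg$. For $X\in\ft$ near $0$, the value $|D_\fg(X_0+X)|$ is a constant multiple of $|D_{\fg'}(X)|$. Lemma \ref{lem:descent}(i) and the induction hypothesis give a uniform bound on a neighborhood of $X_0$ in $\ft$. Finitely many such neighborhoods cover $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
There are finitely many conjugacy classes of maximal tori. So it suffices to treat $\gamma$ in the maximal compact subgroup $T_c$ of one of them, with Lie algebra $\ft$. Let $s\in T_c$, with centralizer $\fg'$. For $X\in\ft$ near $0$, the value $|D_G(se^X)|$ is a constant multiple of $|D_{\fg'}(X)|$. By Lemma \ref{lem:descent}(ii) and Theorem \ref{thm:lie}, there is an open pro-$p$ subgroup $U_s\subset T_c$ such that $|D_G|^{1/2}|\Theta^\dag_\pi|$ is bounded on the regular elements of $sU_s$, uniformly in $\pi\in\Pi_s$.

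The group $U_s$ does not depend on $\ell$. If $sU_s$ meets $G_{\ell'}$, then $s\in G_{\ell'}$, so $\Pi_s$ contains all irreducible representations in characteristic $\ell$. Finitely many cosets $sU_s$ cover $T_c$.
\end{proof}

\section{Tempered characters}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $M$ be a Levi subgroup and $\sigma$ an irreducible complex representation of $M$. Let $\chi_\sigma:M\to\R_{>0}$ be the character for which $\chi_\sigma^{-1}\otimes\sigma$ has unitary central character. In a maximal torus of $M$, the elements that are compact modulo the center of $M$ form a subgroup that is compact modulo that center. The argument just given, applied to representations of the second kind in $\Pi_s$, therefore shows that
\begin{equation}\label{eq:modcenter}
|D_M(\gamma)|^{1/2}|\Theta_\sigma(\gamma)|\ll\chi_\sigma(\gamma).
\end{equation}
This holds for all $\sigma$ and all regular $\gamma\in M$ that are compact modulo the center of $M$.

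Now let $\gamma\in G$ be regular, and let $P=MN$ be the parabolic subgroup that it contracts. Then $\gamma$ is compact modulo the center of $M$. Write $r_P\pi$ for the normalized Jacquet module. Casselman's theorem \cite{Cas77} states that
\[
|D_G(\gamma)|^{1/2}\Theta_\pi(\gamma)=|D_M(\gamma)|^{1/2}\Theta_{r_P\pi}(\gamma).
\]
The length of $r_P\pi$ is bounded in terms of $|W|$, by \cite[2.8 and 2.12]{BZ77}. Some power of $\gamma$ is the product of a compact element and an element of the split center of $M$ that contracts $N$. Since $\pi$ is tempered, Casselman's criterion \cite[III.2.2]{Wal03} gives $\chi_\sigma(\gamma)\le1$ for every constituent $\sigma$ of $r_P\pi$. There are finitely many $M$ up to conjugacy, so \eqref{eq:modcenter} completes the proof.
\end{proof}

Dividing by the formal degree, we obtain the conjecture of \cite{KST16,KST20} with a saving of one full power.

\begin{corollary}\label{cor:KST}
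For every irreducible square-integrable representation $\pi$ with unitary central character and every regular $\gamma\in G$,
\[
\left|\frac{\Theta_\pi(\gamma)}{\deg(\pi)}\right|\le c_G\,|D_G(\gamma)|^{-1/2}\deg(\pi)^{-1}.
\]
\end{corollary}

The exponent of $\deg(\pi)$ cannot be improved, because the characters of square-integrable representations have norm $1$ for the elliptic inner product.

\section{Growth of fixed vectors}

\begin{corollary}\label{cor:fixed}
Let $x$ be a point in the building of $G$, with Moy--Prasad subgroups $G_{x,n}$. There is a constant $c$ such that
\[
\dim_C\pi^{G_{x,n}}\le c\,q^{nd_G}
\]
for all $n\ge0$, all coefficient fields $C$ and all irreducible smooth $C$-representations $\pi$.
\end{corollary}

For a fixed $\pi$, a bound of this shape follows from the local character expansion; see \cite{HC99}, and \cite[\S3]{Tsa25} for $\ell>0$. Bernstein's theorem \cite{Ber74} gives a bound that is uniform in $\pi$, but with a much larger exponent. Marshall and Shin \cite[Appendix A]{MS19} asked whether the exponent $d_G$ holds uniformly. For complex representations of $\mathrm{GL}_n(F)$ they obtained $d_G+\epsilon$. For the same group, Dalal, Gerbelli-Gauthier and Marshall \cite{DGGM} give uniform bounds in terms of the Gelfand--Kirillov dimension. When $G$ is quasi-split, the principal series show that $d_G$ is optimal.

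\begin{proof}
Choose a small lattice $\fk$, close to $0$, such that $\exp(\varpi^n\fk)\subset G_{x,n}$ for all integers $n\ge0$. These subgroups are pro-$p$, so their fixed spaces in $\pi$ and $\pi^\dag$ have the same dimension. We have $|D_G(e^X)|=|D_\fg(X)|$ on $\fk$. By Theorem \ref{thm:main}(i),
\[
\dim_C\pi^{G_{x,n}}\le\avg_{X\in\varpi^n\fk}\Theta^\dag_\pi(e^X)\le c_G\,q^{nd_G}\avg_{X\in\fk}|D_\fg(X)|^{-1/2}.
\]
The last average is finite by \cite[Theorem 15]{HC70}.
\end{proof}

\begin{remark}
Our constants are not effective, and we say nothing about their dependence on $F$. We use that $F$ has characteristic $0$ throughout. We also do not treat the refinement of Corollary \ref{cor:fixed} in which $d_G$ is replaced by the Gelfand--Kirillov dimension of $\pi$.
\end{remark}

\appendix
\section{Facts about lattices}\label{app}

\subsection{The exponential map}\label{app:exp}
The degree $n$ term of the Campbell--Hausdorff series is a combination of iterated brackets whose coefficients have absolute value at most $|p|^{-(n-1)}$ \cite[II, \S8]{Bou72}. For a small lattice $\fj$ and $X,Y\in\fj$, it follows that
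\[
\log(e^Xe^Y)\in X+Y+p^{-1}[\fj,\fj],
\]
where $[\fj,\fj]$ denotes the $\cO$-span of the brackets. Hence $\exp\fj$ is a pro-$p$ group, and $\exp$ carries Haar measure to Haar measure. If $\langle z,[\fj,\fj]\rangle\subset p\cO$, then $\psi_z\circ\log$ is a character of this group. If $\fj=\fj^+\oplus\fj^0\oplus\fj^-$ is a direct sum of Lie sublattices, then successive approximation gives $\exp\fj=\exp(\fj^+)\exp(\fj^0)\exp(\fj^-)$.

\subsection{Lattices from the building}\label{app:BT}
Let $H$ be a twisted Levi subgroup of $G$, possibly $G$ itself. Let $A$ be a maximal split torus of $H$, and let $Z$ be its centralizer in $H$. The group $Z$ acts on the apartment of $A$ in the extended building of $H$ through a homomorphism $v:Z\to X_*(A)\otimes\R$. The image of $v$ is a lattice, and we choose the sign so that $v(\lambda(\varpi))=\lambda$. Let $K_H$ be the stabilizer in $H$ of a special point $y$ of this apartment. Then $\ker v=Z\cap K_H$, and $H=K_HZK_H$ \cite[3.3]{Tit79}.

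Choose a finite Galois extension $E/F$ that splits $H$. The apartment of $A$ lies in the apartment of an $E$-split maximal torus of $H$ containing $A$ \cite[2.6]{Tit79}. Over $E$ the group $H$ is a Levi subgroup of $\bG$, so we may view $y$ in the extended building of $\bG(E)$. Put
\[
\Lambda=\fg\cap\fg(E)_{y,0}.
\]
The Moy--Prasad lattice $\fg(E)_{y,0}$ is $K_H$-stable and is graded by the weights of the $E$-split torus. An element $u\in Z$ carries it to the corresponding lattice at $uy$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda$ is $K_H$-stable;
\item $\Lambda$ is the sum of its intersections with the spaces $\fh_\beta$ and $\fq_{\tau,\beta}$, where $\beta$ runs over the weights of $A$ and $\fq_\tau$ is as in the proof of Theorem \ref{thm:mult};
\item $u\in Z$ maps the weight $\beta$ part of $\Lambda$ into itself whenever $\beta(v(u))\ge0$.
\end{enumerate}
For $H=G$, the lattice $\Lambda$ is standard in the sense of \S\ref{sec:max}.

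\end{document}
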